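\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\setlist[enumerate]{label={(\roman*)}}
\renewcommand\thesubsection{\thesection.\Alph{subsection}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{theorem}

\newcommand{\sA}{\mathscr A}\newcommand{\sE}{\mathscr E}
\newcommand{\sF}{\mathscr F}\newcommand{\sG}{\mathscr G}
\newcommand{\sH}{\mathscr H}\newcommand{\sM}{\mathscr M}
\newcommand{\sN}{\mathscr N}\newcommand{\sO}{\mathscr O}
\newcommand{\sV}{\mathscr V}\newcommand{\sW}{\mathscr W}
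\newcommand{\bC}{\mathbb C}\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}\newcommand{\fn}{\mathfrak n}
\DeclareMathOperator{\rank}{rank}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\divi}{div}

\begin{document}

\title{Viehweg hyperbolicity with small boundary for singular families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Viehweg's hyperbolicity conjecture remains true for stable families with canonical general fiber when each component of the discriminant is given a small weight. Up to a constant depending only on the dimensions, this weight is the size of the singular scheme of the corresponding fiber divided by its canonical volume. The dependence on the volume is optimal. As an application, the number of nodes in a non-isotrivial nodal family over the projective or the affine line grows at least linearly with the volume of the fibers. We also obtain an Arakelov inequality to which singular fibers contribute only through their singular schemes. The main tool is a construction of Hodge sheaves without poles from pluricanonical forms that vanish along these schemes.
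\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

By the work of Parshin and Arakelov on Shafarevich's conjecture, a non-isotrivial family of curves of genus at least two over $\bP^1$ has at least three singular fibers. Viehweg proposed a generalization to all dimensions: if a family of canonically polarized manifolds over a smooth projective variety $B$ has maximal variation and discriminant divisor $D$, then $K_B+D$ is big. This was proved by Campana--P\u aun \cite{CP19}, building on Viehweg--Zuo \cite{VZ02}. It was extended to fibers of general type by Popa--Schnell \cite{PS17}, to log smooth pairs by Wei--Wu \cite{WW23}, and to Whitney equisingular families with Gorenstein rational singularities by Park \cite{Par22}.

In these theorems a fiber with one node counts as much as a fiber that has degenerated completely. Kov\'acs and Taji \cite{KT21} asked what remains of the conjecture when mildly singular fibers are left out of the boundary. Lefschetz pencils show that such fibers cannot simply be ignored. Kov\'acs and Taji proved that they can be ignored if $\det f_*\omega^m_{X/B}$ stays big after a large multiple of their locus has been subtracted.

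Our goal is to determine, with no such positivity assumption, how much of the discriminant is needed. The answer involves a number $\sigma(Y)\ge 0$ attached to every stable variety $Y$, which measures its singular scheme (Definition~\ref{def:sigma}). It vanishes if $Y$ is smooth. If $Y$ has isolated hypersurface singularities, it is the sum of the multiplicities of their Jacobian ideals. In particular, each ordinary double point contributes $2$.

\begin{notation}\label{not:main}
Let $B$ be a smooth complex projective variety of dimension $d\geq1$, let $U\subseteq B$ be a dense open subset, and let $D_\infty$ be the divisorial part of $B\setminus U$. Let $f:X\to U$ be a stable family of relative dimension $n\ge1$ whose generic fiber $F$ has canonical singularities, and set $v:=K_F^n$.

We say that $F$ has \emph{good reduction} along a prime divisor $P\subset B$ if it is birational to the generic fiber of a smooth projective $\sO_{B,P}$-scheme. Let $D_f$ be the sum of the prime divisors that meet $U$ and along which $F$ does not have good reduction. For such a divisor $P$, we write $X_P$ for the geometric generic fiber of $f$ over $P$.
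\end{notation}

\begin{theorem}\label{thm:main}
There is a constant $C=C(n,d)$ with the following property. In the setting of Notation~\ref{not:main}, if $f$ has maximal variation, then
\[
K_B+D_\infty+\sum_{P\subseteq D_f}\min\Big\{1,\ C\,\frac{\sigma(X_P)}{v}\Big\}\,P
\]
is big. If $U=B$, one may take $C=3d\,m_0\,(n+1)^{n+1}$, where $m_0\ge 2$ is any integer with $H^0(F,m_0K_F)\neq0$.
\end{theorem}

\begin{remark}
The least such $m_0$ is bounded in terms of $n$ by \cite{HM06,Tak06}. If $F$ is Gorenstein, it is at most $n+2$, because $h^0(F,mK_F)$ is a polynomial of degree $n$ for $m\geq2$. For $U\ne B$ our constant is not explicit. The relative canonical model of a smooth family of varieties of general type has $D_f=0$, so Theorem~\ref{thm:main} contains Viehweg's conjecture for such families.
\end{remark}

The point is that $C$ does not depend on the Hilbert polynomial of the fibers. For a given collection of isolated singularities, the coefficient of $P$ therefore tends to zero like $1/v$. This rate cannot be improved.

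\begin{example}
Let $B=\bP^d$ be a general linear system of hypersurfaces of degree $e\gg0$ in $\bP^{n+1}$, and let $U$ parametrize the members that are smooth or have a single node. This family has maximal variation, $D_\infty=0$ and $v=e(e-n-2)^n$. Its discriminant $D$ has degree $(n+2)(e-1)^{n+1}$. Hence $K_B+cD$ is big if and only if
\[
c>\frac{d+1}{(n+2)(e-1)^{n+1}},
\]
and the right-hand side is asymptotic to $\frac{d+1}{2(n+2)}\cdot\frac{\sigma(X_P)}{v}$ as $e\to\infty$. This also shows that $C(n,d)$ has to grow at least linearly in $d$.
\end{example}

\subsection{Singularities of families over a line}
A family over $\bP^1$ with smooth general fiber of general type has at least three singular fibers, unless it is birationally isotrivial \cite{VZ01}. Taking degrees in Theorem~\ref{thm:main} bounds the singularities themselves from below.

\begin{corollary}\label{cor:line}
Let $f$ be a non-isotrivial stable family over $\mathbb A^1$ whose generic fiber is canonical, of dimension $n$ and volume $v$. Then
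\[
\sum_{P\in D_f}\sigma(X_P)>\frac{v}{C(n,1)}.
\]
A non-isotrivial family of canonically polarized $n$-folds over $\bP^1$, with smooth general fiber and at worst ordinary double points in every fiber, has more than
\[
\frac{v}{3(n+2)(n+1)^{n+1}}
\]
double points.
\end{corollary}

Thus, over a line, the dimension and the number of nodes already confine the smooth fibers to a bounded family. For $n=1$ and base $\bP^1$, a linear bound is known even for topological Lefschetz fibrations \cite{Sti99}. We know of no earlier bound of this kind for $n\geq 2$.

\subsection{Arakelov inequalities with local terms}
For a semistable family of curves of genus $g\ge2$ with $\delta$ nodes over a curve of genus $b\geq1$, the Miyaoka--Yau inequality reads
\[
K_{X/B}^2\le(2g-2)(2b-2)+3\delta,
\]
cf.\ \cite{Pars88}. In higher dimension, canonical class and Arakelov inequalities are due to Lu--Tan--Zuo \cite{LTZ17}, Kov\'acs--Taji \cite{KT24} and Shentu \cite{She26}, and were recently sharpened by Pfammatter \cite{Pfa26} and Xu \cite{Xu26}. There each component of the discriminant contributes a term proportional to $v$, however mild the degeneration. In the next theorem its contribution depends on the singular scheme instead.

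\begin{theorem}\label{thm:arakelov}
In the setting of Notation~\ref{not:main}, assume that $U=B$. Let $D'$ be a reduced simple normal crossing (snc) divisor, possibly zero, such that $K_B+D'$ is pseudo-effective. Then
\[
n(n+1)\,v\,(K_B+D')+(n+1)^{n+1}\!\!\sum_{P\subseteq D_f,\ P\not\subseteq D'}\!\!\sigma(X_P)\,P\;-\;f_*\big(K_{X/B}^{n+1}\big)
\]
is pseudo-effective. If $d=1$, then $n(n+1)$ may be replaced by $\binom{n+1}{2}$.
\end{theorem}

For instance, a generically smooth family over a curve of genus $b\ge1$ whose fibers have $\delta$ nodes in total, and no other singularities, satisfies
\[
K_{X/B}^{n+1}\le\tbinom{n+1}{2}(2b-2)\,v+2(n+1)^{n+1}\delta .
\]
For $n=1$ the last constant is worse than the classical one. We have not tried to optimize it.

\subsection{Hodge sheaves without poles}
Both theorems rest on a construction that needs no assumption on the Kodaira dimension of the fibers. It also gives the following criterion. Vanishing along the singular scheme is made precise in Definition~\ref{def:forms}.

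\begin{theorem}\label{thm:criterion}
Let $f:X\to B$ be a flat morphism of projective varieties with connected fibers of dimension $n\geq1$, where $B$ is smooth and $X$ has canonical singularities. Let $D'$ and $D''$ be reduced divisors without common components, such that the generic fiber has good reduction along every other prime divisor. Assume that $D'$ is snc and that $(X,f^*D')$ is log canonical over the generic points of $D'$.

Let $0\neq\sF\subseteq f_*\omega_{X/B}^{[m]}$, $m\geq1$, be a subsheaf whose sections vanish to order $(n+1)m$ along the singular scheme of $X_P$ for every $P\subseteq D''$. If $\det\sF$ is big, then $K_B+D'$ is big.
\end{theorem}

The choice $\sF=f_*\omega^{[m]}_{X/B}\otimes\sO_B(-(n+1)mD'')$ recovers \cite[Theorem~1.4]{KT21} for snc boundaries. It asks the forms to vanish along entire fibers. Vanishing along the singular scheme alone is much cheaper, and this is the source of the factor $1/v$.

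In Section~\ref{sec:hodge} we construct, on a Viehweg--Zuo cover, a sheaf of logarithmic forms that contains the pullback of $\Omega^1_B$ as a local direct summand. Its Koszul filtration takes over the role played in \cite{KT21} by the hyperfiltration of the Du~Bois complexes. In Section~\ref{sec:count} we count the vanishing conditions. In Section~\ref{sec:adjoint} we show that the CM class divided by $v$ dominates a fixed multiple of $-(K_B+D_\infty)$, and deduce Theorem~\ref{thm:main}.

The use of fiber products, cyclic covers and Higgs sheaves goes back to Viehweg and Viehweg--Zuo \cite{VZ01,VZ02}, and the passage to $K_B$ is due to Campana--P\u aun \cite{CP19}. Twisting a Koszul complex on a blow-up is familiar from the Skoda complex \cite[\S9.6]{Laz04}. The count of vanishing conditions is in the spirit of Fern\'andez del Busto's proof of Bogomolov's inequality \cite{FdB95}.

\section{Preliminary definitions and notation}

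\subsection{Stable families}
A \emph{stable variety} is a connected projective semi-log canonical scheme with ample canonical divisor. A \emph{stable family} over a smooth variety $T$ is a flat projective morphism $X\to T$ with stable fibers and with $K_{X/T}$ $\bQ$-Cartier. It has \emph{maximal variation} if its moduli map is generically finite onto its image.

\begin{fact}\label{fact:stable}
Let $f:X\to T$ be a stable family of relative dimension $n$ over a smooth variety, with canonical generic fiber.
\begin{enumerate}
\item The pair $(X,f^*\Theta)$ is log canonical for every reduced snc divisor $\Theta$ on $T$ \cite[Chapter~4]{Kol23}. Applying this locally to smooth divisors $\Theta$ shows that $X$ is canonical.
\item Stable varieties of fixed dimension and volume form a proper Deligne--Mumford stack with projective coarse space \cite{Kol23}. In particular, after a generically finite base change, $f$ extends to a stable family over a smooth projective variety. Stable extensions over a smooth base are unique.
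\item If $T$ is projective, then $K_{X/T}$ is nef, and it is big if $f$ has maximal variation. The \emph{CM class} $f_*(K_{X/T}^{n+1})$ is the pullback of an ample $\bQ$-line bundle on the coarse moduli space \cite{Fuj18,PX17}.
\end{enumerate}
\end{fact}

\begin{notation}\label{not:kappa}
In the setting of Notation~\ref{not:main}, choose a generically finite morphism $\tau:T\to B$ from a smooth projective variety, with $\bC(T)/\bC(B)$ Galois, such that the pullback of $f$ extends to a stable family $f_T:X_T\to T$. Let $\kappa_T$ be its CM class, and set $\kappa:=\tau_*\kappa_T/\deg\tau$. If the moduli map extends to a morphism on $B$, then $\kappa$ is the pullback of the ample class in Fact~\ref{fact:stable}(iii).
\end{notation}

\subsection{The size of the singular scheme}
Let $Y$ be a stable variety of dimension $n$ over an algebraically closed field of characteristic zero, and let $rK_Y$ be Cartier. The \emph{Nash ideal} $\fn_r\subseteq\sO_Y$ is defined by
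\[
\operatorname{im}\big((\Omega^n_Y)^{\otimes r}\to\sO_Y(rK_Y)\big)=\fn_r\cdot\sO_Y(rK_Y).
\]
It is trivial on the smooth locus. Choose a projective birational morphism $\nu:Y'\to Y$, with $Y'$ normal, such that $\fn_r\sO_{Y'}=\sO_{Y'}(-rN_Y)$ is invertible. The $\bQ$-divisor $N_Y$ does not depend on $r$, and $\sO_{Y'}(\nu^*K_Y-N_Y)$ is an invertible quotient of $\nu^*\Omega_Y^n$.

Let $a(Y)$ be the least real number $a\ge1$ such that
\[
\deg\sM+(a-1)\deg\rho^*K_Y\ge0
\]
for every morphism $\rho$ from a smooth projective curve to $Y$ and every invertible quotient $\sM$ of $\rho^*\Omega^n_Y$. If $hK_Y$ is very ample, then $\Omega^n_Y((n+1)hK_Y)$ is globally generated, so $a(Y)\le1+(n+1)h$.

\begin{definition}\label{def:sigma}
With $A:=a(Y)\,\nu^*K_Y$, set
\[
\sigma(Y):=\sum_{j=1}^n\Big(A^n-A^{n-j}\cdot(A-N_Y)^j\Big).
\]
\end{definition}

This does not depend on $\nu$. Each summand is non-negative, because $A$ and $A-N_Y$ are nef and $N_Y$ is effective.

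\begin{remark}
If $Y$ has isolated singularities, then $N_Y$ maps to a finite set and only $j=n$ contributes. Hence
\[
\sigma(Y)=-(-N_Y)^n=r^{-n}\sum_{y}e(\fn_r\sO_{Y,y}),
\]
where $e$ is the Hilbert--Samuel multiplicity. At a hypersurface singularity $\fn_1$ is the Jacobian ideal. By \cite{Tei73}, its multiplicity is the sum of the Milnor numbers of the singularity and of a general hyperplane section.
\end{remark}

\subsection{Movable classes}
A curve class $\alpha$ on $B$ is \emph{movable} if it is non-negative on all effective divisors. For a torsion free sheaf $\sG\neq0$ we write $\mu_\alpha(\sG)=c_1(\sG)\cdot\alpha/\rank\sG$ and
\[
\mu^+_\alpha(\sG):=\max\{0,\mu_{\alpha}^{\max}(\sG)\}.
\]
Recall that $\mu_\alpha^{\max}$ is additive under tensor products \cite{GKP16}. We use the theorem of Campana and P\u aun in the following form.

\begin{lemma}\label{lem:CP}
Let $\Delta$ be an $\mathbb R$-divisor on $B$ with snc support and coefficients in $[0,1]$.
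\begin{enumerate}
\item If $K_B+\Delta$ is pseudo-effective, then $\mu^+_\alpha(\Omega^1_B(\log\lfloor\Delta\rfloor))\le(K_B+\Delta)\cdot\alpha$ for every movable class $\alpha$.
\item If $K_B+\Delta$ is not big, then there is a movable class $\alpha\ne0$ such that $(K_B+\Delta)\cdot\alpha\le0$ and $\mu^+_\alpha(\Omega^1_B(\log\lfloor\Delta\rfloor))=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i) we may assume that $\Delta$ is rational, by approximating it from above. On an adapted cover $\pi$, the orbifold cotangent bundle of $(B,\Delta)$ has determinant $\pi^*(K_B+\Delta)$ and contains $\pi^*\Omega^1_B(\log\lfloor\Delta\rfloor)$. By \cite[Theorem~1.3]{CP19}, all its quotients have non-negative degree on $\pi^*\alpha$. So every subsheaf $\sG\subseteq\Omega^1_B(\log\lfloor\Delta\rfloor)$ satisfies $c_1(\sG)\cdot\alpha\le(K_B+\Delta)\cdot\alpha$. The right-hand side is non-negative, and (i) follows.

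For (ii), let $H$ be a general, sufficiently ample divisor. Then $K_B+\Delta+tH$ lies on the boundary of the pseudo-effective cone for some $t\in[0,1)$. Choose a movable class $\alpha\ne0$ that vanishes on it, and apply (i) to $\Delta+tH$.
\end{proof}

\section{Systems of Hodge sheaves without poles}\label{sec:hodge}

In this section the family need not be stable.

\begin{notation}\label{not:hodge}
Let $U$ be a dense open subset of a smooth projective variety $B$ of dimension $d$. Let $f:X\to U$ be a flat projective morphism with connected fibers of dimension $n\geq 1$, where $X$ is canonical. Let $F$ be the generic fiber and set $L:=K_{X/U}$.

Let $D'$ and $D''$ be reduced divisors on $B$ without common components. We assume that $D'$ is snc and contains the divisorial part of $B\setminus U$, and that $F$ has good reduction along every prime divisor outside $D'+D''$.

When a prime divisor $P\subset B$ is fixed, we write $R:=\sO_{B,P}$ and choose $t=t_1,t_2,\dots,t_d\in R$ such that $t$ is a uniformizer and the $dt_j$ are a basis of $\Omega^1_{B,P}$. A subscript $R$ denotes base change to $R$.
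\end{notation}

If $rL$ is Cartier, the map $(\Omega^n_{X/U})^{\otimes r}\to\sO_X(rL)$ defines the relative Nash ideal $\fn_r\subseteq\sO_X$ as before. For a stable family it restricts to the Nash ideal of each fiber.

\begin{definition}\label{def:forms}
Let $s\in H^0(F,mK_F)$.
\begin{enumerate}
\item The form $s$ is \emph{logarithmic} at $P$ if $s\otimes(\frac{dt}{t}\wedge dt_2\wedge\dots\wedge dt_d)^{\otimes m}$ has a pole of order at most $m$ along every vertical prime divisor of every normal proper birational model of $F$ over $R$.
\item Suppose that $P$ meets $U$ and that $s\in H^0(X_R,mL)$. Then $s$ \emph{vanishes to order $k$ along the singular scheme of $X_P$} if
\[
\ord_E(s)\ge k\cdot\min\{\tfrac1r\ord_E(\fn_r),\ \ord_E(t)\}
\]
for every prime divisor $E$ over $X_R$. Here $\ord_E(s)$ is the coefficient of $E$ in the pullback of the $\bQ$-Cartier divisor $\divi(s)$.
\end{enumerate}
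\end{definition}

Let $X'$ be a regular projective model of $F$ over $R$ whose reduced special fiber $\Sigma'$ is snc. Condition (i) says that $s$ is a section of $\Omega^n_{X'/B}(\log\Sigma')^{\otimes m}$. By the logarithmic ramification formula, it can be checked after a finite base change. The inequality in (ii) persists for divisors on alterations of $X_R$.

\begin{definition}\label{def:Em}
For $m\geq1$, let $\sE_m$ be the reflexive sheaf on $B$ with generic stalk $H^0(F,mK_F)$ whose stalk at a prime divisor $P$ consists of
\begin{enumerate}
\item the forms that are logarithmic at $P$, if $P\subseteq D'$;
\item the forms that vanish to order $(n+1)m$ along the singular scheme of $X_P$, if $P\subseteq D''$;
\item all of $H^0(X_R,mL)$, otherwise.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:slope}
For every nonzero subsheaf $\sF\subseteq\sE_m$ and every movable class $\alpha$,
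\[
\mu_\alpha(\sF)\le nm\cdot\mu^+_\alpha\big(\Omega^1_B(\log D')\big).
\]
If $d=1$, then $nm$ may be replaced by $nm/2$.
\end{theorem}

\subsection{Splitting off the forms of the base}
Poles of a Higgs field appear because $dt$ vanishes somewhere on the special fiber. We shrink the cotangent sheaf until $dt$ becomes part of a basis, keeping track of the determinant. This is done in two different ways, according to which term attains the minimum in Definition~\ref{def:forms}(ii).

\begin{lemma}\label{lem:local}
Let $P\not\subseteq D'$. There is a regular integral projective $R$-scheme $f':X'\to\operatorname{Spec}R$, with snc reduced special fiber $\Sigma'$ and with function field finite over that of $F$, carrying the following data. There is an open cover $X'=X'_1\cup X'_2$ with $X_1'\ne\emptyset$, and there are locally free subsheaves $\sV_j\subseteq\Omega^1_{X'}(\log\Sigma')|_{X'_j}$ of rank $n+d$, such that
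\begin{enumerate}
\item $f'^*\Omega^1_B\subseteq\sV_j$, and the quotient $\sW_j$ is locally free;
\item $\sV_1\subseteq\sV_2$ on $X'_1\cap X'_2$;
\item every $s\in\sE_{m,P}$ is a section of $(\det\sW_j)^{\otimes m}$ on $X'_j$.
\end{enumerate}
In (iii), $\det\sW_j$ is viewed as a sheaf of rational relative $n$-forms.
\end{lemma}

\begin{proof}
If $P\not\subseteq D''$, let $X'=X'_1$ be a smooth projective model over $R$, and take $X_2'=\emptyset$ and $\sV_1=\Omega^1_{X'}$. Then (iii) holds because $X$ is canonical.

Let $P\subseteq D''$. By adjoining roots of local equations of $rL$ and then resolving, we find a regular projective alteration $\pi:X'\to X_R$ with $\Sigma'$ snc and with the following properties.
\begin{itemize}
\item The divisor $\pi^*L$ is integral.
\item The image of $\pi^*\Omega^n_{X/U}$ in $\sO_{X'}(\pi^*L)$ is an invertible sheaf $\sO_{X'}(\pi^*L-N)$.
\item With $\Phi:=\divi(t)$, the ideal $\sO_{X'}(-N)+\sO_{X'}(-\Phi)$ is an invertible sheaf $\sO_{X'}(-G)$.
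\end{itemize}
The effective divisors $N-G$ and $\Phi-G$ are disjoint. Let $X'_1$ and $X_2'$ be their respective complements, so that $G=N$ on $X'_1$ and $G=\Phi$ on $X_2'$. Every $s\in\sE_{m,P}$ is a section of $m(\pi^*L-(n+1)G)$. So (iii) will follow once we know that
\begin{equation}\label{eq:det}
\sO_{X'}(\pi^*L-(n+1)G)\subseteq\det\sW_j\quad\text{on }X_j'.
\end{equation}

On $X'_1$ define, inside the sheaf of rational $1$-forms,
\[
\sV_1:=f'^*\Omega^1_B+\sO_{X'}(-G)\cdot\pi^*\Omega^1_X .
\]
Near a point of $X_1'$, the sheaf $\sO_{X'}(\pi^*L-N)$ is generated by $dx_1\wedge\dots\wedge dx_n$ for suitable local functions $x_i$ on $X$. For any local function $y$ on $X$, write
\[
dy=\sum_j a_j\,dt_j+\sum_i b_i\,dx_i
\]
with rational coefficients. By Cramer's rule, $b_i$ is the quotient of a section of $\Omega^n_{X/U}$ by $dx_1\wedge\dots\wedge dx_n$, so it is regular. Likewise $a_j$ is the quotient of a section of $\Omega_X^{n+d}$ by $dt_1\wedge\dots\wedge dt_d\wedge dx_1\wedge\dots\wedge dx_n$. The numerator is a section of $\sO_{X'}(\pi^*K_X)$, and the denominator generates $\sO_{X'}(\pi^*K_X-N)$. Hence $a_j$ is a section of $\sO_{X'}(N)=\sO_{X'}(G)$.

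If $\gamma$ is a local equation of $G$, it follows that the forms $dt_j$ and $\gamma\,dx_i$ are a basis of $\sV_1$. This proves (i) for $j=1$, and gives $\det\sW_1=\sO_{X'}(\pi^*L-N-nG)$, which is \eqref{eq:det}.

On $X'_2$ define
\[
\sV_2:=f'^*\Omega^1_B+t\cdot\Omega^1_{X'}(\log\Sigma').
\]
Locally $\Omega^1_{X'}(\log\Sigma')\simeq f'^*\Omega^1_B(\log P)\oplus\Omega^1_{X'/B}(\log\Sigma')$, with both summands locally free. Since $t\,\Omega^1_B(\log P)\subseteq\Omega^1_B$, we obtain (i) with $\sW_2=t\,\Omega^1_{X'/B}(\log\Sigma')$. Thus
\[
\det\sW_2=\sO_{X'}\big(K_{X'/B}+\Sigma'-(n+1)\Phi\big).
\]
As $X$ is canonical, we have $K_{X'/B}\ge\pi^*L$, and \eqref{eq:det} follows.

Finally, $G=\Phi$ on $X'_1\cap X'_2$, which gives (ii).
\end{proof}

\subsection{The Higgs sheaf generated by a root}
Let $g:Z\to B$ be a surjective morphism of smooth projective varieties, of relative dimension $w$. Let $D_g$ be a reduced divisor such that $g$ is smooth outside $D_g$ and $\Sigma:=(g^*D_g)_{\rm red}$ is snc. Outside a subset of codimension two in $B$, the sheaves
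\[
\sH^k:=R^kg_*\Omega^{w-k}_{Z/B}(\log\Sigma)
\]
are locally free. The Koszul filtration of $\Omega^{w-k}_Z(\log\Sigma)$ gives connecting maps
\[
\theta:\sH^k\to\sH^{k+1}\otimes\Omega^1_B(\log D_g).
\]
By \cite{KO68,Ste77}, this is the system of Hodge bundles of the Deligne extension of $R^wg_*\bC$ with residues in $[0,1)$.

\begin{fact}\label{fact:neg}
If $\sN\subseteq\bigoplus_k\sH^k$ is a $\theta$-invariant subsheaf, then $-c_1(\sN)$ is pseudo-effective on $B$.
\end{fact}

Indeed, $\det\sN$ lies in the kernel of the Higgs field of an exterior power, and subsheaves of such kernels have weakly positive duals \cite{Zuo00,PW16}; see also \cite[Lemma~3.1]{Xu26}. One applies this on a birational model of $B$ on which $D_g$ becomes snc, and pushes forward.

\begin{proof}[Proof of Theorem~\ref{thm:slope}]
Throughout the proof we ignore subsets of codimension two in $B$. Set $\sA:=\det\sF$, $\ell:=m\rank\sF$ and $w:=n\ell$. Antisymmetrization gives an injection $\sA^{\otimes m}\to\sE_m^{\otimes\ell}$. Fix a nonzero rational section $e$ of $\sA$, and let
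\[
s\in H^0(F,mK_F)^{\otimes\ell}=H^0(F^\ell,mK_{F^\ell})
\]
be the image of $e^m$.

For each $P\not\subseteq D'$ fix the data of Lemma~\ref{lem:local}, using one and the same resolution of $X$ for all but finitely many $P$. Choose $g:Z\to B$ as above, with $D_g\geq D'+D''$ and with function field finite over that of $F^\ell$, such that
\begin{itemize}
\item $s=\zeta^m$ for a rational relative $w$-form $\zeta$ on $Z$, and
\item for each $P\not\subseteq D'$, the $\ell$ projections lift to morphisms $q_i:Z_R\to X'$.
\end{itemize}
This is possible because $Z$ only has to dominate finitely many given varieties. As $F^\ell$ is canonical, $\zeta$ is regular on the generic fiber of $g$. So $e\mapsto\zeta$ defines a nonzero rational map from $\sA$ to $\sH^0$.

\begin{claim}\label{claim:poles}
For every $k\ge0$, the assignment $e\mapsto\theta^k(\zeta)$ defines a morphism
\[
\sA\longrightarrow\sH^k\otimes\Omega^1_B(\log D')^{\otimes k}.
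\]
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:poles}]
Fix a prime divisor $P$. We may assume that $P\subseteq D_g$, since enlarging $D_g$ does not change $\sH^k$. After multiplying $e$ and $\zeta$ by the same rational function on $B$, we may also assume that $e$ generates $\sA$ at $P$. Then $s$ is a sum of products of $\ell$ elements of $\sE_{m,P}$, one from each factor.

If $P\subseteq D'$, these elements are logarithmic. Hence $s$ is a section of $\Omega^w_{Z/B}(\log\Sigma)^{\otimes m}$ on $Z_R$, and so $\zeta\in\sH^0_P$. As $\theta$ has logarithmic poles, the claim holds at $P$.

Let $P\not\subseteq D'$. For $\epsilon\in\{1,2\}^\ell$, set
\[
Z_\epsilon:=\bigcap_iq_i^{-1}(X'_{\epsilon_i}),\qquad
\sV^\epsilon:=\sum_iq_i^*\sV_{\epsilon_i}\subseteq\Omega^1_Z(\log\Sigma)|_{Z_\epsilon}.
\]
The amalgamated sum of the sheaves $q_i^*\sV_{\epsilon_i}$ over $g^*\Omega^1_B$ is locally free. Its map onto $\sV^\epsilon$ is generically an isomorphism, hence an isomorphism. So there is an exact sequence of locally free sheaves
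\begin{equation}\label{eq:eps}
0\to g^*\Omega^1_B\to\sV^\epsilon\to\bigoplus_iq_i^*\sW_{\epsilon_i}\to0.
\end{equation}
By Lemma~\ref{lem:local}(iii), $\zeta^m$ is a section of the $m$-th power of the determinant of the last term. Since $Z$ is normal, $\zeta$ is a section of that determinant.

The sheaves $\sV^\epsilon$ do not glue, but they have a common subsheaf with the same properties. For a point $y\in Z_R$ of codimension one, put $\epsilon(y)_i=1$ if $q_i(y)\in X'_1$, and $\epsilon(y)_i=2$ otherwise. Let $\sV$ be the sheaf of rational $1$-forms that lie in $(\sV^{\epsilon(y)})_y$ at every such point $y$. These stalks equal those of $\Omega^1_Z$ for all but finitely many $y$. Hence $\sV$ is a coherent reflexive sheaf on $Z_R$, and
\[
g^*\Omega^1_B\subseteq\sV\subseteq\Omega^1_Z(\log\Sigma).
\]
For $y\in Z_\epsilon$ we have $\epsilon(y)_i\le\epsilon_i$ for all $i$, so $\sV_y\subseteq\sV^\epsilon_y$ by Lemma~\ref{lem:local}(ii). As $\sV^\epsilon$ is locally free, this gives $\sV|_{Z_\epsilon}\subseteq\sV^\epsilon$. Restricting local retractions of \eqref{eq:eps}, we see that $g^*\Omega^1_B$ is locally a direct summand of $\sV$.

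Set $\sW:=\sV/g^*\Omega^1_B$, and write $\bigwedge^{[p]}$ for reflexive exterior powers. The form $\zeta$ is a global section of $\bigwedge^{[w]}\sW$, because this holds in codimension one. Since locally $\sV\simeq g^*\Omega^1_B\oplus\sW$, the Koszul filtration of $\bigwedge^{[p]}\sV$ yields exact sequences
\[
0\to g^*\Omega^1_B\otimes{\textstyle\bigwedge^{[p-1]}}\sW\to
\big({\textstyle\bigwedge^{[p]}}\sV\big)/\mathrm{Fil}^2\to{\textstyle\bigwedge^{[p]}}\sW\to0 .
\]
They map to the corresponding sequences for $\Omega^p_Z(\log\Sigma)$, whose terms are locally free. Therefore the sheaves $\sG^k:=R^kg_*\bigwedge^{[w-k]}\sW$ come with connecting maps
\[
\sG^k\to\sG^{k+1}\otimes\Omega^1_B
\]
and with morphisms $\sG^k\to\sH^k$ that are compatible with $\theta$. As $\zeta\in\sG^0$, we conclude that $\theta^k(\zeta)\in\sH^k_P\otimes(\Omega^1_{B,P})^{\otimes k}$.
\end{proof}

Let $\sN_j\subseteq\sH^j$ be the image of $\sA\otimes T_B(-\log D')^{\otimes j}$, and let $k\le w$ be maximal with $\sN_k\ne0$. Then $\theta(\sN_k)=0$, so Fact~\ref{fact:neg} gives
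\[
0\ge\mu_\alpha(\sN_k)\ge c_1(\sA)\cdot\alpha-k\,\mu_\alpha^{\max}\big(\Omega^1_B(\log D')\big).
\]
Since $k\le nm\rank\sF$, this is the first assertion.

If $d=1$, then $\sN_j\simeq\sA\otimes T_B(-\log D')^{\otimes j}$ for $j\le k$. Applying Fact~\ref{fact:neg} to $\bigoplus_j\sN_j$ gives $\deg\sA\le\frac k2\deg(K_B+D')$, and the second assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
By the log canonicity assumption, sections of $\sF$ are logarithmic along $D'$. So $\sF\subseteq\sE_m$. If $K_B+D'$ is not big, Lemma~\ref{lem:CP}(ii) and Theorem~\ref{thm:slope} give a movable class $\alpha\ne0$ with $c_1(\sF)\cdot\alpha\le0$. Then $\det\sF$ is not big.
\end{proof}

\section{Direct image sheaves and the singular scheme}\label{sec:count}

We return to Notation~\ref{not:main} and keep writing $L=K_{X/U}$. We first show that the cost of the vanishing conditions is bounded in terms of the special fiber alone. In particular, the bound does not depend on the way in which the family degenerates to that fiber.

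\begin{proposition}\label{prop:length}
Let $P$ be a prime divisor meeting $U$. Let $\lambda_P(m)$ be the colength in $H^0(X_R,mL)$ of the module of forms that vanish to order $(n+1)m$ along the singular scheme of $X_P$. Let $\eta>0$. Then, for all sufficiently large and divisible $m$,
\[
\lambda_P(m)\le\frac{((n+1)m)^{n+1}}{(n+1)!}\,\big(\sigma(X_P)+\eta\big).
\]
\end{proposition}

\begin{proof}
Let $\pi:X'\to X_R$ be a projective resolution on which $\fn_r\sO_{X'}=\sO_{X'}(-rN)$ and $(\fn_r,t^r)\sO_{X'}=\sO_{X'}(-rG)$ are invertible. Set $\Phi:=\divi(t)$ and $G':=\Phi-G$. As before, $G'$ and $N-G$ are effective and disjoint. Fix a rational number $a\ge a(X_P)$, and put
\[
A:=a\,\pi^*L,\qquad M:=A-G .
\]

We first check that $M$ is nef on the geometric special fiber. There $M\equiv A+G'$, so $M$ is non-negative on curves not contained in $\supp G'$. Near $\supp G'$ we have
\begin{equation}\label{eq:MG}
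M=A-N=(a-1)\pi^*L+(\pi^*L-N).
\end{equation}
The sheaf $\sO_{X'}(\pi^*L-N)$ is an invertible quotient of $\pi^*\Omega^n_{X/U}$. So $M$ is non-negative on the remaining curves by the definition of $a(X_P)$.

Put $h:=(n+1)m$. Then $\lambda_P(m)$ is the length of $H^0(m\pi^*L)/H^0(m\pi^*L-hG)$. Since $L$ is relatively ample, there is a section of $(ha-m)L$ whose pullback does not vanish identically on any component of $G$. Multiplication by it embeds this module in $H^0(hA)/H^0(hA-hG)$. Fix $q$ such that $qA$ and $qG$ are Cartier, and filter by the multiples of $qG$. This gives
\[
\lambda_P(m)\le\sum_{k=0}^{h/q-1}h^0\big(qG,\ (h-kq)A+kqM\big).
\]
Here $qG$ is a projective scheme of dimension $n$ over a coefficient field of the completion of $R$. The terms do not decrease if we add a fixed very ample divisor. If that divisor is positive enough, they become Euler characteristics by Fujita's vanishing theorem \cite[Theorem~1.4.35]{Laz04}. By Riemann--Roch,
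\begin{align*}
\lambda_P(m)&\le\frac{h^{n+1}}{n!}\int_0^1G\cdot\big((1-x)A+xM\big)^n\,dx+O(h^n)\\
&=\frac{h^{n+1}}{(n+1)!}\sum_{j=0}^nG\cdot A^{n-j}\cdot M^j+O(h^n).
\end{align*}

It remains to bound these intersection numbers. Since $G$ is vertical, we have $\Phi\cdot A^{n-j}\cdot M^j=a^nv$. The fiber $X_P$ is reduced, so $f$ is smooth at its generic points. Hence $G'$ contains the strict transform $Y'$ of the special fiber with coefficient one. As $A$ and $M$ are nef, \eqref{eq:MG} yields
\[
G\cdot A^{n-j}\cdot M^j=a^nv-G'\cdot A^{n-j}\cdot M^j\le a^nv-Y'\cdot A^{n-j}\cdot(A-N)^j .
\]
The restriction of $N$ to the normalization of $Y'$ is $N_{X_P}$. So the sum over $j$ of the right-hand sides tends to $\sigma(X_P)$ as $a\to a(X_P)$.
\end{proof}

\begin{theorem}\label{thm:kappa}
In the setting of Notations~\ref{not:main} and~\ref{not:kappa}, let $D'\geq D_\infty$ be a reduced snc divisor, and let $D''$ be the sum of the components of $D_f$ not in $D'$. Then, for every movable class $\alpha$,
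\[
\kappa\cdot\alpha\le n(n+1)\,v\,\mu^+_\alpha\big(\Omega^1_B(\log D')\big)+(n+1)^{n+1}\sum_{P\subseteq D''}\sigma(X_P)\,P\cdot\alpha .
\]
If $d=1$, then $n(n+1)$ may be replaced by $\binom{n+1}2$.
\end{theorem}

\begin{proof}
By Fact~\ref{fact:stable}(i) we are in the setting of Notation~\ref{not:hodge}. For sufficiently divisible $m$, let $\sM_m:=f_{T*}\sO(mK_{X_T/T})$. Then $\rank\sM_m=vm^n/n!+O(m^{n-1})$, and the Knudsen--Mumford expansion \cite{KM76} gives
\[
c_1(\sM_m)=\frac{m^{n+1}}{(n+1)!}\,\kappa_T+O(m^n).
\]
We compare $\sM_m$ with $\tau^*\sE_m$ over a prime divisor $P\subset B$. Let $\overline R$ be the integral closure of $R$ in $\bC(T)$, so that $T_R=\operatorname{Spec}\overline R$, and let $\Lambda$ be the module of sections of $\sM_m$ over $\overline R$.

If $P\not\subseteq D'$, then $\Lambda=H^0(X_R,mL)\otimes_R\overline R$ by flat base change.

Let $P\subseteq D'$. By uniqueness of stable extensions, the Galois group preserves $\Lambda$. Its elements are logarithmic by Fact~\ref{fact:stable}(i), so its invariant elements lie in $\sE_{m,P}$. Let $(b_i)$ be an $R$-basis of $\overline R$ and $(b_i^*)$ the dual basis for the trace form. Every $x\in\Lambda$ satisfies $x=\sum_ib_i^*\Tr(b_ix)$. Hence $t^c\Lambda\subseteq\overline R\cdot\sE_{m,P}$ for an integer $c$ that does not depend on $m$. So the loss in the determinant along $P$ is $O(m^n)$.

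Taking determinants and pushing forward to $B$, we obtain
\[
c_1(\sE_m)\cdot\alpha\ge\frac{m^{n+1}}{(n+1)!}\,\kappa\cdot\alpha-\sum_{P\subseteq D''}\lambda_P(m)\,P\cdot\alpha-O(m^n).
\]
Now bound the left-hand side by Theorem~\ref{thm:slope} and $\lambda_P(m)$ by Proposition~\ref{prop:length}. Let $m\to\infty$, and then let $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:arakelov}]
Here $\kappa=f_*(K_{X/B}^{n+1})$. By Theorem~\ref{thm:kappa} and Lemma~\ref{lem:CP}(i), the divisor in the statement is non-negative on every movable class.
\end{proof}

\section{Positivity of the CM class and hyperbolicity of the base}\label{sec:adjoint}

Maximal variation makes $\kappa$ big. To get a constant that is independent of the volume, we need a uniform version of this fact.

\begin{proposition}\label{prop:adjoint}
In the setting of Notations~\ref{not:main} and~\ref{not:kappa}, assume that $f$ has maximal variation, that $B\setminus U=D_\infty$ is snc, and that the moduli map extends to a morphism on $B$. Then
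\[
K_B+D_\infty+\frac cv\,\kappa
\]
is big for a constant $c=c(n,d)$. If $U=B$, one may take $c=3dm_0$.
\end{proposition}

As $\kappa$ is nef and big, it is enough to prove pseudo-effectivity for a smaller value of $c$.

\subsection{Complete families}
Assume that $U=B$. Let $B_0\subseteq B$ be a dense open set on which the moduli map is quasi-finite, and over which the fibers are canonical and have nonzero $m_0$-th plurigenus.

\begin{claim}\label{claim:rational}
Every rational curve meeting $B_0$ has $\kappa$-degree at least $v/m_0$.
\end{claim}

\begin{proof}
Let $h:Y\to\bP^1$ be the induced stable family over the normalization of the curve. Let $Y_0$ be a general fiber and $L_Y:=K_{Y/\bP^1}$. By Fact~\ref{fact:stable}, $Y$ is canonical and $L_Y$ is nef and big. Since
\[
m_0L_Y-2Y_0\sim K_Y+(m_0-1)L_Y,
\]
Kawamata--Viehweg vanishing gives $H^1\big(\bP^1,h_*\sO_Y(m_0L_Y)\otimes\sO(-2)\big)=0$. So every summand of the nonzero bundle $h_*\sO_Y(m_0L_Y)$ has positive degree, and $m_0L_Y-Y_0$ has a nonzero section. Intersecting with $L_Y^n$ gives $m_0L_Y^{n+1}\ge v$.
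\end{proof}

Suppose that $K_B+2dm_0\kappa/v$ is not pseudo-effective. Adding a small ample $\bQ$-divisor to $m_0\kappa/v$, we get an ample $\bQ$-divisor $H$ such that $K_B+2dH$ is not pseudo-effective. By \cite{BDPP13} there is a curve $\Gamma$ meeting $B_0$ with $(K_B+2dH)\cdot\Gamma<0$. By the theorem of Miyaoka and Mori \cite{MM86}, a general point of $\Gamma$ lies on a rational curve whose $H$-degree is at most
\[
2d\,\frac{H\cdot\Gamma}{-K_B\cdot\Gamma}<1 .
\]
This contradicts Claim~\ref{claim:rational}, and proves Proposition~\ref{prop:adjoint} for $U=B$. \qed

\subsection{The general case}
When $D_\infty\neq0$, the family over a rational curve need not have a stable extension. We replace bend and break by two boundedness theorems.

\begin{fact}\label{fact:bounded}
\leavevmode
\begin{enumerate}
\item \cite[Theorem~1.7]{Bir19} Let $(S,D_S)$ be a projective log canonical pair with $D_S$ reduced, $S$ of Fano type and $-(K_S+D_S)$ nef. Then there is a $\bQ$-divisor $\Gamma\ge0$ such that $(S,D_S+\Gamma)$ is log canonical and $q(K_S+D_S+\Gamma)\sim0$, where $q$ depends only on $\dim S$.
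\item \cite[Theorem~8.1]{BZ16}, cf.\ \cite{HMX14}. Let $(Y,\Delta_Y)$ be a projective log canonical pair with $q\Delta_Y$ integral and $K_Y+\Delta_Y$ big. Then $K_Y+(1-\varepsilon)\Delta_Y$ is big, for a rational number $\varepsilon>0$ that depends only on $q$ and $\dim Y$.
\end{enumerate}
\end{fact}

\begin{proof}[Proof of Proposition~\ref{prop:adjoint}]
Fix $q$ that works in (i) in all dimensions at most $d$. Then fix $\varepsilon$ that works in (ii) in all dimensions at most $n+d$. We show that $K_B+D_\infty+\kappa/(\varepsilon v)$ is pseudo-effective.

Suppose not. Choose a small ample $\bQ$-divisor $A$ and a general effective $\bQ$-divisor $H\sim_\bQ\kappa/(\varepsilon v)+A$, such that $(B,D_\infty+H)$ is log canonical and $K_B+D_\infty+H$ is not pseudo-effective. Since $H$ is ample, $D_\infty+H$ is $\bQ$-linearly equivalent to a klt boundary. By \cite[Corollary~1.3.3]{BCHM10}, a $(K_B+D_\infty+H)$-minimal model program $B\dashrightarrow B_1$ ends with a Mori fiber space.

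Let $S$ be its general fiber. Let $D_S$, $\kappa_S$ and $A_S$ be the restrictions to $S$ of the pushforwards of $D_\infty$, $\kappa$ and $A$. The relative Picard number is one, so $\kappa_S$ and $A_S$ are ample. Hence
\begin{equation}\label{eq:fano}
-\Big(K_S+D_S+\frac{\kappa_S}{\varepsilon v}\Big)\quad\text{is ample,}
\end{equation}
and so is $-(K_S+D_S)$. Moreover $S$ is klt and $(S,D_S)$ is log canonical, so $S$ is of Fano type. Choose $\Gamma$ as in Fact~\ref{fact:bounded}(i). It is $\bQ$-Cartier and has no component in common with $D_S$.

The inverse of $B\dashrightarrow B_1$ contracts no divisor. So there is a smooth open subset $S^\circ\subseteq S\setminus D_S$, with complement of codimension at least two in $S\setminus D_S$, that is identified with a subvariety of $U$. Since $S$ is general, the induced family $f^\circ:X^\circ\to S^\circ$ has maximal variation and canonical generic fiber. We compactify it in two ways.

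First, let $Y$ be a smooth projective variety containing a resolution $Y^\circ$ of $X^\circ$ as an open subset. Let $\Gamma_Y$ be the closure of the strict transform of $(f^\circ)^*\Gamma$. Let $\Delta_Y$ be the sum of $\Gamma_Y$, the closure of the reduced exceptional divisor of $Y^\circ\to X^\circ$, and $Y\setminus Y^\circ$. We choose $Y$ so that this is a divisor with snc support. The fibers of $f^\circ$ are reduced, so the coefficients of $\Delta_Y$ lie in $\frac1q\mathbb Z\cap[0,1]$.

Second, let $\tau:T\to S$ now be a generically finite morphism from a smooth projective variety over which $f^\circ$ extends to a stable family $f_T:X_T\to T$. Write $L_T:=K_{X_T/T}$ and
\[
K_T+\Theta=\tau^*(K_S+D_S+\Gamma)\sim_\bQ0 .
\]
We may assume that $\Theta$ has snc support. Its coefficients are at most one. The CM class $\kappa_T$ of $f_T$ satisfies $\tau_*\kappa_T\sim_\bQ(\deg\tau)\,\kappa_S$, because over the codimension one points of $S$ both classes are pulled back from the moduli space.

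Choose a smooth projective variety $W$ with a birational morphism $\pi:W\to X_T$ such that the natural generically finite map $\rho:W\to Y$ is a morphism. Define crepant pullbacks by
\begin{align*}
K_W+\Delta_1&=\rho^*(K_Y+\Delta_Y),\\
K_W+\Delta_2&=\pi^*(K_{X_T}+f_T^*\Theta)\sim_\bQ\pi^*L_T .
\end{align*}
All coefficients of $\Delta_1$ and $\Delta_2$ are at most one; for $\Delta_2$ this follows from Fact~\ref{fact:stable}(i). The two divisors agree along every prime divisor of $W$ that dominates a divisor of $X^\circ$, because there both are the crepant pullback of $(X^\circ,(f^\circ)^*\Gamma)$.

Any other prime divisor of $W$ that is not contracted by $\rho$ dominates a component of $\Delta_Y-\Gamma_Y$, and so has coefficient one in $\Delta_1$. It follows that
\[
(\deg\rho)(K_Y+\Delta_Y)\ge\rho_*(K_W+\Delta_2).
\]
Since $L_T$ is big, so is $K_Y+\Delta_Y$. By Fact~\ref{fact:bounded}(ii), $K_Y+\Delta_Y-\varepsilon\Gamma_Y$ is big as well.

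We transport this divisor to $X_T$. Let $E$ be a prime divisor of $X_T$. As $f_T$ is flat, there are three cases.
\begin{itemize}
\item $E$ dominates a divisor of $X^\circ$. Then $\Delta_1=\Delta_2$ and $\rho^*\Gamma_Y=f_T^*\tau^*\Gamma$ along $E$.
\item The image of $E$ in $S$ is a component of $D_S$. Then $E$ has coefficient one in $\Delta_2$ and coefficient zero in $f_T^*\tau^*\Gamma$.
\item $E$ lies over a $\tau$-exceptional divisor.
\end{itemize}
Consequently there is an effective $\tau$-exceptional divisor $\Xi$ such that
\[
\pi_*\rho^*(K_Y+\Delta_Y-\varepsilon\Gamma_Y)\le K_{X_T}+f_T^*(\Theta-\varepsilon\tau^*\Gamma+\Xi).
\]
Thus $L_T+f_T^*(\Xi-\varepsilon\tau^*\Gamma)$ is big.

Let $h$ be an ample divisor on $S$, and let $s:=\dim S$. Intersect this big divisor with $L_T^n\cdot(f_T^*\tau^*h)^{s-1}$, which is a product of nef classes. The term involving $\Xi$ vanishes, and we obtain
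\[
\kappa_S\cdot h^{s-1}\ge\varepsilon v\,\Gamma\cdot h^{s-1}=-\varepsilon v\,(K_S+D_S)\cdot h^{s-1}.
\]
This contradicts \eqref{eq:fano}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:line}}
Remove a suitable closed subset of codimension at least two from $U$, and blow up $B$ outside the remaining open set. In this way we arrange that $B\setminus U=D_\infty$, that $D_\infty+D_f$ is snc, and that the moduli map is a morphism on $B$. The new divisor in Theorem~\ref{thm:main} pushes forward to the old one, so it suffices to treat this case.

By Proposition~\ref{prop:adjoint}, $K_B+D_\infty+c\kappa/v$ is big for $c=c(n,d)$. If the original family was defined on all of $B$, we apply the proposition before blowing up, and obtain the same conclusion with $c=3dm_0$. Set
\[
C:=c\,(n+1)^{n+1},\qquad
\Delta:=D_\infty+\sum_{P\subseteq D_f}\min\Big\{1,\ C\,\frac{\sigma(X_P)}v\Big\}P,\qquad D':=\lfloor\Delta\rfloor .
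\]

Suppose that $K_B+\Delta$ is not big. By Lemma~\ref{lem:CP}(ii) there is a movable class $\alpha\ne0$ with $(K_B+\Delta)\cdot\alpha\le0$ and $\mu_\alpha^+(\Omega^1_B(\log D'))=0$. Theorem~\ref{thm:kappa} then gives
\[
\frac cv\,\kappa\cdot\alpha\le\sum_{P\subseteq D''}C\,\frac{\sigma(X_P)}v\,P\cdot\alpha=(\Delta-D')\cdot\alpha .
\]
Since $D_\infty\le D'$, we find
\[
\Big(K_B+D_\infty+\frac cv\,\kappa\Big)\cdot\alpha\le(K_B+\Delta)\cdot\alpha\le0 .
\]
But a big divisor is positive on every nonzero movable class. This contradiction proves Theorem~\ref{thm:main}.

For $U=\mathbb A^1\subset\bP^1$, the theorem gives $\frac Cv\sum_P\sigma(X_P)>1$. For $U=\bP^1$ and a generically smooth nodal family with $\delta$ double points, it gives $2\delta C/v>2$ with $C=3m_0(n+1)^{n+1}$, and we may take $m_0\le n+2$. This proves Corollary~\ref{cor:line}. \qed

\end{document}
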